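# Finiteness of knot types and existence of minimisers for scale invariant curvature energies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Möbius energies of Kusner and Sullivan, and the integral Menger curvature and tangent-point energies at their scale invariant exponents, on closed connected submanifolds of any dimension and codimension. For each of these energies at most $e^{C(1+E)}$ isotopy classes have a representative of energy at most $E$. No bound on diameter, volume, density or curvature is needed. Moreover, the Möbius energies attain their infimum in every prime class, for instance in every class of tori in $\mathbb S^3$, within a family of asymptotically flat manifolds that includes all $C^1$ submanifolds. This carries the finiteness and existence theorems of Freedman, He and Wang over to all dimensions. For curves we find that scale invariant integral Menger curvature bounds the stick number linearly. Examples in codimension two show that the exponential rate is optimal.

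Mathematics Subject Classification (2020): 49Q10, 28A75, 57K45

## 1 Introduction

In [FHW] Freedman, He and Wang proved two theorems on O'Hara's Möbius energy of closed curves in $\mathbb R^3$. The number of knot types below an energy level is finite and grows at most exponentially, and every prime knot type contains a minimiser. Kusner and Sullivan [KS] extended the energy to $m$-dimensional submanifolds $X\subset\mathbb R^n$ by setting
$$\mathcal E_L(X):=\int_X\int_X\frac{L(R_{xy}T_x,T_y)}{|x-y|^{2m}}\,d\mathcal H^m(x)\,d\mathcal H^m(y).$$
Here $T_x$ is the tangent plane, $R_{xy}$ is the reflection in $(x-y)^\perp$, and $L$ measures the angle $\theta$ between two planes. Their main example is $L=(1-\cos\theta)^m$.

It is natural to ask whether the two theorems survive for $m\ge2$. In [SSM, Section 1] the problem of finding a higher-dimensional Möbius energy that is accessible to variational methods is called wide open. Since then O'Hara [OH] has proved self-repulsiveness under uniform curvature bounds, and Käfer and von der Mosel [KM] have shown that sufficiently flat sets of finite energy are Lipschitz submanifolds. We know of no finiteness theorem, and of no existence theorem in a nontrivial class, for any $m\geq 2$.

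The finiteness question also arises for the energies that go back to Gonzalez and Maddocks [GM]. Let $\mathcal K(x_0,\dots,x_{m+1})$ be the $(m+1)$-volume of the simplex with these vertices, divided by the $(m+2)$-th power of its diameter. For $1\le l\le m+2$ and $q>m$ put
$$\mathcal M^l(X):=\int_{X^l}\sup_{x_l,\dots,x_{m+1}\in X}\mathcal K(x_0,\dots,x_{m+1})^{lm}\,d\mathcal H^m(x_0)\cdots d\mathcal H^m(x_{l-1}),$$
$$\mathcal T^q(X):=\int_X\int_X\frac{\operatorname{dist}(y-x,T_x)^q}{|x-y|^{2m+q}}\,d\mathcal H^m(x)\,d\mathcal H^m(y),$$
$$\mathcal T^G(X):=\int_X\sup_{y\in X\setminus\{x\}}\frac{\operatorname{dist}(y-x,T_x)^m}{|x-y|^{2m}}\,d\mathcal H^m(x).$$
All of these are scale invariant. For $m=1$ the inverse circumradius is at least $4\mathcal K$, so our upper bounds also apply to the classical energies $\mathcal U_1$, $\mathcal I_2$ and $\mathcal M_3$ of [Sch, SSM].

Above the scale invariant exponent, isotopy finiteness was proved for curves in [SSM]. In all dimensions it is due to Kolasiński, Strzelecki and von der Mosel [KSM], under a diameter bound. Their estimate blows up as the exponent decreases to the critical one, where uniform $C^{1,\alpha}$ bounds are lost. The scale invariant case, including sharp bounds for the stick number, is posed as a problem already for curves in [SSM, Section 1.1]. For curves, $\mathcal T^2$ is known to bound the crossing number [BS], and minimising sequences of $\mathcal T^q$ are analysed in [BRSV]. The recent papers [DS, DM] identify circles and hyperspheres as absolute minimisers of Menger and tangent-point energies, respectively.

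We work with the *admissible sets* of Definition 2.2. They are topological manifolds with a well-defined smooth knot type. Every closed $C^1$ submanifold is admissible, and its knot type is its ambient isotopy class. Prime classes are defined in Definition 6.1.

**Theorem 1.1 (Main result).** *Let $1\le m<n$ and $\mathcal F\in\{\mathcal E_L,\mathcal M^l,\mathcal T^q,\mathcal T^G\}$.*

- *There is a constant $C_{\mathcal F}$, depending only on $\mathcal F$, $m$ and $n$, such that the connected admissible sets with $\mathcal F\le E$ have at most $e^{C_{\mathcal F}(1+E)}$ knot types.*
- *Let $K$ be a prime isotopy class in $\mathbb S^n$. Then $\mathcal E_L$ attains its infimum among the connected admissible sets with knot type in $K$. This applies to every class of tori in $\mathbb S^3$.*

The proof also gives linear bounds for classical invariants.

**Proposition 1.2 (Linear bounds).** *Let $X$ be connected and admissible. Its knot type contains a smooth manifold whose second fundamental form satisfies $\int|\mathrm{II}|^m\le C_{\mathcal F}(1+\mathcal F(X))$. The same bound holds for*

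- *the sum of the Betti numbers of this manifold,*
- *the stick number of the knot type, if $(m,n)=(1,3)$.*

**Proposition 1.3 (The bounds are sharp).** *Let $n=m+2$. There is $c_{\mathcal F}>0$ such that for all large $E$ at least $e^{c_{\mathcal F}E}$ types of smooth knotted $m$-spheres have a representative with $\mathcal F\le E$. For $m=1$ the linear order of the bound for the stick number is optimal as well.*

The theorem also improves the known count above the critical exponent. Replace the exponent $lm$ in $\mathcal M^l$ by $p>lm$. By Hölder's inequality, connected manifolds of volume one and energy at most $E$ have at most $\exp(C(1+E^{lm/p}))$ knot types, with $C$ independent of $p$. We make no claim about smoothness of the minimisers or about existence in composite classes.

Our starting point is the idea behind Scholtes' tangency theorems [Sch, Lemmas 6.1 and 7.1]. At the scale invariant exponent, pieces of a set that have definite density in a ball and lie in non-degenerate position cost a fixed amount of energy, whatever the radius. He uses this at one point to obtain weak tangents. We use it at all points and scales at once, to count the balls in which a set is not flat.

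There are two obstacles. First, his density hypothesis does not hold uniformly, as thin tubes show. We find that half of the non-flat balls have few smaller non-flat balls nearby, and that near these the density bound is automatic. Second, like his weak tangents, the approximating planes may rotate over arbitrarily long ranges of scales. We untwist and shorten these ranges.

Several other ingredients have precedents. Sums over non-flat balls go back to Jones [J] and were compared with Menger-type curvatures of Ahlfors regular measures in [LW]. Linked spheres yield measure bounds in [SM], and energy quanta for $\mathcal E_L$ appear in [KM]. Our smooth models follow Reifenberg [R, DT] and are written as zero sets as in [FMN]. Decompositions into bodies and necks are used in [AC], compressed dyadic trees in [BEG], and the use of Möbius maps against pulling tight is the idea of [FHW].

Section 2 fixes notation and Section 3 counts the non-flat balls. Necks are treated in Section 4. The two parts of Theorem 1.1 are proved in Sections 5 and 6, and Section 7 contains the examples. Two technical matters are placed in the appendix.

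## 2 Curvature energies, flatness and knot types

We identify an $m$-plane $P$ in the Grassmannian $G$ with its orthogonal projection and use the operator norm. Balls $B_r(x)$ are open, and $\omega_m$ is the volume of the unit $m$-ball. Constants $C,c>0$ depend only on $m$ and $n$, as does the small number $\varepsilon_0>0$. The constant $C_{\mathcal F}$ may also depend on the energy.

Two sets are *$\delta$-close in $U$* if every point of either set that lies in $U$ has distance at most $\delta$ from the other set. Here $\delta$ may be a function of that point, and we omit $U=\mathbb R^n$.

**Definition 2.1 (Flat balls).** Let $X$ be closed, $x\in X$ and $r>0$. The ball $(x,r)$ is *$\varepsilon$-flat with plane $P$* if $X$ and $x+P$ are $\varepsilon r$-close in $B_r(x)$.

For small $\varepsilon$ the triangle inequality gives the following facts.

- **(F1)** If $(x,r)$ is $\varepsilon$-flat, $y\in X$ and $B_s(y)\subset B_r(x)$, then $(y,s)$ is $(2\varepsilon r/s)$-flat with the same plane. For $y=x$ the factor $2$ can be dropped.
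- **(F2)** Two planes with which a ball is $\varepsilon$-flat differ by at most $C\varepsilon$.
- **(F3)** Let $X$ and $Y$ be $\varepsilon r$-close in $B_{3r}(y)$, where $y\in Y$, and let $x\in X$ be nearest to $y$. If $(x,2r)$ is $\varepsilon$-flat for $X$, then $(y,r)$ is $C\varepsilon$-flat for $Y$.

**Definition 2.2 (Good balls, admissible sets).** Let $X\neq\emptyset$ be compact with $\mathcal H^m(X)<\infty$. Suppose that for $\mathcal H^m$-a.e. $x\in X$ the sets $(X-x)/r$ converge locally in Hausdorff distance to a plane $T_x$ as $r\downarrow0$. A ball $(x,r)$ is *$\varepsilon$-good* if it is $\varepsilon$-flat with a plane $P$ such that
$$\mathcal H^m\{y\in X\cap B_r(x):\|T_y-P\|>\varepsilon\}\le\varepsilon r^m. \tag{1}$$
We call $X$ *admissible* if for every $\varepsilon>0$ there is $r_0>0$ such that all $(x,r)$ with $x\in X$ and $r\le r_0$ are $\varepsilon$-good. We write $\mu_X$ for the image of $\mathcal H^m|_X$ under $x\mapsto(x,T_x)$.

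Admissibility is preserved by diffeomorphisms defined near $X$. By Reifenberg's theorem [R, DT], a compact set all of whose small balls are $\varepsilon_0$-flat is a closed topological $m$-manifold.

**Definition 2.3 (The integrand $L$).** We assume that $L:G\times G\to[0,\infty)$ is continuous, $O(n)$-invariant and positive off the diagonal, and that $L(P,Q)/\|P-Q\|^q$ is bounded for some $q>m$.

We also allow $L$ to depend on oriented planes, as the example of [KS] does. In that case $K$ is a class of orientable manifolds, admissible sets come with a measurable orientation of their tangent planes, and $P$ in (1) is oriented. Oriented planes are compared by the distance of their unit $m$-vectors, and $R_{xy}$ is followed by a reversal of orientation. The proofs below cover both cases.

The energy $\mathcal E_L$ is Möbius invariant [KS]. Indeed, a Möbius map $\psi$ with $D\psi(x)=\lambda_xO_x$, $O_x\in O(n)$, satisfies $|\psi x-\psi y|^2=\lambda_x\lambda_y|x-y|^2$ and $R_{\psi x\,\psi y}O_x=O_yR_{xy}$. The energy vanishes on round spheres and is finite on closed smooth manifolds.

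Each of our energies has the form $\mathcal F(X)=\int_{X^l}f_X$ for some $l$. The integrand $f_X\geq0$ is multiplied by $\lambda^{-lm}$ under a dilation by $\lambda$.

A *gauge* is a positive $1$-Lipschitz function $\rho$ on $\mathbb R^n$. A set $X$ is *$\varepsilon$-flat below $\rho$* if $(x,r)$ is $\varepsilon$-flat whenever $x\in X$ and $r\le\rho(x)$. The next two lemmas are proved in Appendix A.

**Lemma 2.4 (Smooth models).** *Let the compact set $X$ be $\varepsilon$-flat below $\rho$, where $\varepsilon\le\varepsilon_0$, and let $P_x$ be a plane for $(x,\rho(x))$. There is a closed smooth $m$-submanifold $M$ which is $C\varepsilon\rho$-close to $X$ and has the following property. For $x\in X$ and $s=\rho(x)/1000$, the part of $M$ in*
$$Z_x:=\{y:|P_x(y-x)|<s,\ |P_x^\perp(y-x)|<s\}$$
*is the graph, over the whole base disc, of a function $u$ with $|u|/s+|Du|+s|D^2u|\le C\varepsilon$. In particular $M$ is $C\varepsilon$-flat below $10^{-4}\rho$.*

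We call $M$ a *model of $X$ at the gauge $\rho$*.

**Lemma 2.5 (Knot type and its stability).** *Let the compact set $X$ be $\varepsilon_0$-flat below some gauge.*

- *All models of $X$ lie in one ambient isotopy class $[X]$, the knot type of $X$.*
- *If $X$ is a $C^1$ submanifold, it is ambient isotopic to its models, and smoothly so if it is smooth.*
- *If compact sets $X$ and $Y$ are $\varepsilon_0$-flat below $\rho$ and $\varepsilon_0\rho$-close, then $[X]=[Y]$.*

## 3 Lower estimates of the measure and the number of bad balls

We first show that flatness at all smaller scales can replace a density hypothesis.

**Lemma 3.1 (Linked spheres).** *Let $X$ be admissible. Let $(x,r)$ be $\delta$-flat with plane $P$, where $0<\delta\le\varepsilon_0$, and let $(x,2^{-k}r)$ be $\varepsilon_0$-flat for all $k\ge1$. Then the sphere $\Gamma_0:=\{x+\nu:\nu\perp P,\ |\nu|=r/2\}$ is not contractible in $\mathbb R^n\setminus X$, and*
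$$\mathcal H^m(X\cap B_r(x))\ge(1-2\delta)^m\omega_mr^m.$$

*Proof.* **Step 1.** Let $r_k=2^{-k}r$ and let $\Gamma_k$ be the corresponding sphere for $(x,r_k)$. By (F1) and (F2) consecutive planes differ by at most $C\varepsilon_0$. Shrinking and turning therefore gives a homotopy from $\Gamma_0$ to $\Gamma_k$ that keeps distance at least $r_k/4$ from $X$.

For large $k$ let $M_k$ be a model at the constant gauge $1000r_k$. As $X$ is admissible, we can take $M_k$ to be $o(r_k)$-close to $X$, so the homotopy avoids $M_k$. The flat disc bounded by $\Gamma_k$ meets $M_k$ transversally in exactly one point. Hence $\Gamma_k$ and $\Gamma_0$ have linking number $1$ modulo $2$ with $M_k$. A contraction of $\Gamma_0$ in $\mathbb R^n\setminus X$ would avoid $M_k$ for large $k$, which is impossible.

**Step 2.** Let $p\in P$ with $|p|<(1-2\delta)r$. The sphere $\{x+p+\nu:\nu\perp P,\ |\nu|=2\delta r\}$ is homotopic to $\Gamma_0$ in $B_r(x)\setminus X$, so the disc it bounds meets $X$. Thus the projection of $X\cap B_r(x)$ to $x+P$ covers a disc of radius $(1-2\delta)r$. ∎

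Fix $\varepsilon\le\varepsilon_0$. If $\mathcal F=\mathcal E_L$, a ball is *bad* if it is not $\varepsilon$-good. For the other energies it is *bad* if it is not $\varepsilon$-flat. For each $r\in2^{\mathbb Z}$ with $r\le d:=\operatorname{diam}X$ choose a maximal $r$-separated set $N_r$ of centres of bad balls of radius $r$. Put
$$\mathcal N:=\{(x,r):x\in N_r\}.$$
This set is finite if $X$ is admissible.

**Proposition 3.2 (The energy counts the bad balls).** *For every connected admissible set $X$ we have $\#\mathcal N\le C(\mathcal F,\varepsilon,m,n)\,(1+\mathcal F(X))$.*

*Proof.* **Step 1.** For $a=(x,r)$ and $b=(y,s)$ in $\mathcal N$ put
$$w(a,b):=(s/r)^{1/2}\,(1+|x-y|/r)^{-n-1}\quad\text{if }s\le r,$$
and $w(a,b):=0$ otherwise. As $N_r$ is $r$-separated, $\sum_aw(a,b)\le C_0$ for every $b$, with $C_0=C_0(n)$. So at least half of all $a\in\mathcal N$ satisfy
$$\sum_bw(a,b)\le2C_0. \tag{2}$$
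We call these *isolated*. For $j\in\mathbb N$ and $a=(x,r)$ let
$$e_j(a):=r^{-lm}(\mathcal H^m)^{\otimes l}\{\mathbf x\in(X\cap B_{jr}(x))^l:f_X(\mathbf x)\ge r^{-lm}/j\}.$$
For fixed $r$, a given $\mathbf x$ is counted for at most $Cj^n$ centres. The sum of $r^{-lm}$ over the dyadic $r$ with $r^{-lm}\le jf_X(\mathbf x)$ is at most $2jf_X(\mathbf x)$. Hence
$$\sum_{a\in\mathcal N}e_j(a)\le Cj^{n+1}\mathcal F(X).$$
At most $Cj^n$ elements of $\mathcal N$ have $r>d/j$. It therefore suffices to find $j$, independent of $X$, such that $e_j(a)\ge1/j$ for every isolated $a$ with $r\le d/j$.

Suppose there is no such $j$. After rescaling we obtain connected admissible sets $X_j$ with $\operatorname{diam}X_j\ge j$, for which $(0,1)$ is bad and isolated and
$$e_j(0,1)<1/j. \tag{3}$$
A subsequence converges locally in Hausdorff distance to a closed unbounded set $Y\ni0$. We will show that $(0,1)$ is not bad for large $j$.

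**Step 2.** Let $y\in Y$ and $\delta\in(0,1)$. We claim that there are a dyadic $\sigma<\delta$ and, for all large $j$, points $z_j\in X_j\cap B_{2\delta}(y)$ such that
$$\text{no ball }(z_j,s)\text{ with dyadic }s\le\sigma\text{ is bad.} \tag{4}$$
Choose $y_j\in X_j$ with $y_j\to y$. By (2), for dyadic $s\le 1$ the centres in $B_\delta(y_j)$ of bad balls of radius $s$ are covered by at most $2C_0(4+|y|)^{n+1}s^{-1/2}$ balls of radius $s$. Summed over all dyadic $s\le\sigma$, the diameters of these balls are at most $C(4+|y|)^{n+1}\sigma^{1/2}$. This is less than $\delta$ for small $\sigma$.

On the other hand $X_j$ is connected, so the $1$-Lipschitz function $|\cdot-y_j|$ maps $X_j\cap B_\delta(y_j)$ onto $[0,\delta)$. Some point $z_j$ is therefore not covered, which proves the claim. Lemma 3.1 now gives $\mathcal H^m(X_j\cap B_\sigma(z_j))\ge\omega_m\sigma^m/2$. In particular,
$$\liminf_{j\to\infty}\mathcal H^m(X_j\cap U)>0\quad\text{for every open set }U\text{ that meets }Y. \tag{5}$$
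From now on we fix one such choice of $z_j$ and $\sigma$, and planes $P_j$ witnessing that $(z_j,\sigma)$ is not bad.

**Step 3.** We show that $Y$ lies in an $m$-plane $P$.

**Case 1:** $\mathcal F=\mathcal M^l$. If $Y$ contained $m+2$ affinely independent points, then $\mathcal K$ would have a positive lower bound on a product of neighbourhoods of them. By (5) this contradicts (3).

For the other cases let $\mu_j=\mu_{X_j}$. Pass to a subsequence along which $\mu_j(U)$ converges in $[0,\infty]$ for all $U$ in a countable base of $\mathbb R^n\times G$. Let $V$ be the complement of the union of those $U$ for which the limit is zero. Every neighbourhood of a point of $V$ then has $\liminf\mu_j>0$, while $\mu_j\to0$ on compact sets disjoint from $V$. By (5) and the compactness of $G$, the projection of $V$ to $\mathbb R^n$ is $Y$.

**Case 2:** $\mathcal F\in\{\mathcal T^q,\mathcal T^G\}$. Take $(0,P)\in V$. A point $y\in Y\setminus P$ would contradict (3), since the integrand has a positive lower bound near $((0,P),y)$.

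**Case 3:** $\mathcal F=\mathcal E_L$. In the same way (3) gives
$$R_{xy}T=T'\quad\text{for all }(x,T),(y,T')\in V\text{ with }x\ne y.$$
Choose $(y_k,T_k)\in V$ with $|y_k|\to\infty$ such that $y_k/|y_k|$ and $T_k$ converge. Then $R_{xy_k}T_k$ tends to a plane $P$ that does not depend on $x$. Hence $V=Y\times\{P\}$.

Now $R_{xy}P=P$ forces $x-y\in P\cup P^\perp$ for all $x,y\in Y$. Since $0\in Y$, it follows that $Y\subset P$ or $Y\subset P^\perp$.

The set $X_j\cap B_\sigma(z_j)$ has measure at least $\omega_m\sigma^m/2$. Outside a subset of measure at most $\varepsilon\sigma^m+o(1)$, its tangent planes are within $\varepsilon$ of both $P_j$ and $P$. So $\|P_j-P\|\le2\varepsilon$ for large $j$. By flatness there are $z_j'\in X_j\cap B_\sigma(z_j)$ with $|P(z_j'-z_j)|\ge\sigma/4$. This excludes $Y\subset P^\perp$.

**Step 4.** We show that $Y=P$. As $Y\subset P$, we have $\operatorname{dist}(z_j,P)\to0$, and the unoriented planes satisfy $\|P_j-P\|\le3\varepsilon$ for large $j$. Let $p\in P$ and $\tau>0$. The sphere of Lemma 3.1 for $(z_j,\sigma)$ is homotopic to $\{p+\nu:\nu\perp P,\ |\nu|=\tau\}$ within a compact subset of $\mathbb R^n\setminus P$ that does not depend on $j$. For large $j$ this subset misses $X_j$, so the disc bounded by the latter sphere meets $X_j$. Thus $p\in Y$.

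Consequently $(0,1)$ is $\varepsilon$-flat with plane $P$ for large $j$. In Case 3 condition (1) holds too, because $V=Y\times\{P\}$. So $(0,1)$ is not bad, a contradiction. ∎

## 4 Necks and how to shorten them

From now on $\varepsilon=\varepsilon(m,n)$ is fixed so small that every quantity $C\varepsilon$ below is less than $\varepsilon_0$ and less than the number $\eta$ of Lemma B.1. In this section $X$ is connected and admissible, with finite energy and diameter $d$.

**Lemma 4.1 (Marked points).** *There is a finite set $S\subset X$ with $\operatorname{diam}S=d$ and $\#S\le C_{\mathcal F}(1+\mathcal F(X))$ that has the following property. If $r\le d$ and $(x,r)$ is not $2\varepsilon$-flat, then $S\cap B_{3r}(x)$ contains two points whose distance lies in $[r/2,2r]$.*

*Proof.* Take two points realising the diameter. For each $(y,t)\in\mathcal N$ add $y$ and a point of $X$ at distance $t/2$ from $y$. Proposition 3.2 bounds $\#S$.

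If $r>d/2$, the first two points will do. Otherwise let $t\in[r,2r)$ be dyadic. By (F1) the ball $(x,t)$ is bad, so there is $y\in N_t\cap B_t(x)$. We use $y$ and its partner. ∎

Let $h(x)$ be the distance from $x$ to the second nearest point of $S$. This is a gauge, and by Lemma 4.1 the set $X$ is $2\varepsilon$-flat below $h/3$.

**Definition 4.2 (Clusters and necks).** For $I\subsetneq S$ with $\#I\ge2$ let $d_I:=\operatorname{diam}I$ and $D_I:=\operatorname{dist}(I,S\setminus I)$. We call $I$ a *cluster* if $D_I\ge2^{40}d_I$. We then fix $c_I\in I$ and define its *neck* by
$$A_I:=\{a_I\le|x-c_I|\le b_I\},\qquad a_I:=2^{10}d_I,\quad b_I:=2^{-10}D_I.$$

Two clusters are disjoint or nested, since otherwise $D_I\le d_J$ and $D_J\le d_I$. So there are at most $\#S$ clusters. For disjoint clusters the balls $B_{D_I/2}(c_I)$ are disjoint. For $I\subsetneq J$ we have $B_{D_I}(c_I)\subset B_{2d_J}(c_J)$. Hence the larger shells $\hat A_I:=\{2d_I<|x-c_I|<D_I/2\}$ are pairwise disjoint. On $\hat A_I$ we have
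$$|x-c_I|/2\le h(x)\le2|x-c_I|. \tag{6}$$
Let $Q_0$ be the axis-parallel cube of side $4d$ centred at a point of $S$, and let $\Omega:=Q_0\setminus\bigcup_IA_I$.

**Lemma 4.3 (The complement of the necks is small).** *We have $\int_\Omega h^{-n}\,dx\le C\,\#S$.*

*Proof.* **Step 1.** Let $x\in\Omega$, $r=h(x)\le3nd$, $\Lambda=2^{21}n$ and $I=S\cap\overline B_{\Lambda r}(x)$. Suppose that $\operatorname{diam}I<r/\Lambda$. Then $I\ne S$, all points of $I$ have distance between $r/2$ and $2r$ from $x$, and $D_I\ge(\Lambda-2)r$. So $I$ is a cluster and $x\in A_I$, which is false. Hence $\operatorname{diam}I\ge r/\Lambda$.

**Step 2.** Enumerate $S$ so that each $s_i$, $i\geq2$, is a point farthest from $\{s_1,\dots,s_{i-1}\}$. Call this distance $\delta_i$, and put $\delta_1=\infty$. The $\delta_i$ do not increase. With $\tau=r/(3\Lambda)$, every point of $S$ is within $\tau$ of some $s_i$ with $\delta_i>\tau$.

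Two points of $I$ at distance at least $3\tau$ thus give distinct points $s_k,s_i$ with $k<i$ and $\tau<\delta_i\le|s_i-s_k|\le3\Lambda r$. Moreover $|x-s_i|\le2\Lambda r<6\Lambda^2\delta_i$. So on $\Omega$ we have
$$h^{-n}\le\sum_{i\ge2}(3\Lambda/\delta_i)^n\,\mathbf 1_{B_{6\Lambda^2\delta_i}(s_i)},$$
and it remains to integrate. ∎

**Lemma 4.4 (Shape of the models).** *Let $M$ be a model of $X$ at a gauge $\rho\le h/3$.*

*(a) If $y\in M$, $r\le d/2$ and $(y,r)$ is not $C\varepsilon$-flat for $M$, then $S\cap B_{7r}(y)$ contains two points whose distance lies in $[r,4r]$.*

*(b) Let $I$ be a cluster with $c_I=0$, let $t\in[a_I/4,4b_I]$, and let $\rho=h/3$ on $\{t/8\le|x|\le8t\}$. Then $(0,8t)$ is $2\varepsilon$-flat for $X$ with a plane $P_t$, and $M$ is $C\varepsilon t$-close to $P_t$ in $B_{6t}(0)$. In $\{t/4<|x|<4t\}$ it coincides with the graph of a function $u$ over $P_t$ with $|u|/t+|Du|\le C\varepsilon$.*

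*Proof.* (a) By Lemma 2.4 we have $r>10^{-4}\rho(y)$. So $M$ and $X$ are $C\varepsilon r$-close in $B_{3r}(y)$. Apply (F3) and Lemma 4.1.

(b) We have $S\cap B_{24t}(0)=I$ and $d_I<4t$, so Lemma 4.1 gives $P_t$. The closeness follows from $\rho\le Ct$ on $B_{8t}(0)$.

Let $p\in P_t$ with $t/5\le|p|\le5t$, and choose $x\in X$ with $|x-p|\le16\varepsilon t$. By (6), $\rho(x)$ is comparable to $t$. Hence $\|P_x-P_t\|\le C\varepsilon$ by (F1) and (F2). All points of $M\cap B_{6t}(0)$ above a neighbourhood of $p$ lie in $Z_x$, where $M$ is a single graph of slope at most $C\varepsilon$. ∎

**Lemma 4.5 (Shortening a neck).** *Let $M$ be a model at the gauge $h/3$, and let $I$ be a cluster with $c_I=0$, $a=a_I$ and $b=b_I$. There is a diffeomorphism $\Phi_I$ of $\mathbb R^n$, isotopic to the identity, such that*

- *$\Phi_I$ is the identity for $|x|\ge3b/4$ and a similarity for $|x|\le3a/2$,*
- *$\Phi_I(A_I)=\{b/64\le|x|\le b\}$,*
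- *in $\{b/256<|x|<4b\}\subset\Phi_I(\hat A_I)$, the manifold $\Phi_I(M)$ coincides with the graph of a function $u$ over a plane through $0$, with $|u|/b+|Du|\le C\varepsilon$.*

*Proof.* **Step 1.** Choose $b/2=t_0>\dots>t_k=2a$ with consecutive ratios in $[\sqrt2,2]$, and put $P=P_{t_0}$. Consecutive planes $P_{t_i}$ differ by at most $C\varepsilon$. So there are rotations $O_i$ with $O_0=\mathrm{id}$, $O_iP_{t_i}=P$ and $\|O_{i+1}-O_i\|\le C\varepsilon$. Interpolate them by a smooth path $O(t)$ in $SO(n)$ that is constant for $t\le2a$ and for $t\ge b/2$ and satisfies $t\|O'(t)\|\le C\varepsilon$.

The diffeomorphism $x\mapsto O(|x|)x$ preserves norms, and its differential is within $C\varepsilon$ of $O(|x|)$. By Lemma 4.4(b), in $\{a/4<|x|<4b\}$ the image of $M$ is a graph over $P$ with
$$|u(p)|/|p|+|Du(p)|\le C\varepsilon. \tag{7}$$

**Step 2.** Multiply $u$ by $\chi(|p|)$, where $0\le\chi\le1$, $\chi=0$ on $[4a,b/4]$, $\chi=1$ outside $(2a,b/2)$, and $t|\chi'(t)|\le C$. This preserves (7). It is achieved by an ambient isotopy supported in $\{3a/2<|x|<3b/4\}$. The new manifold coincides with $P$ in $\{5a\le|x|\le b/4\}$.

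**Step 3.** Apply $x\mapsto\varphi(|x|)x/|x|$, where $\varphi'>0$, $\varphi(t)=bt/(64a)$ for $t\le6a$, and $\varphi(t)=t$ for $t\ge b/5$. This map preserves $P$ and is a dilation wherever the manifold differs from $P$. So (7) still holds. Let $\Phi_I$ be the composition of the three maps. ∎

## 5 Bounded energy implies finitely many knot types

For a closed smooth submanifold $M$ define
$$g_M(x):=\inf\{r+|x-y|:y\in M,\ (y,r)\text{ is not }\varepsilon_0\text{-flat for }M\}.$$
This is a gauge, and $M$ is $\varepsilon_0$-flat below $g_M/2$.

**Proposition 5.1 (A representative of linear complexity).** *In the situation of Section 4 there is a smooth $M'\in[X]$, contained in the ball of radius $3d/2$ about the centre of $Q_0$, with*
$$\int_{Q_0}g_{M'}^{-n}\,dx\le C_{\mathcal F}(1+\mathcal F(X)).$$

*Proof.* Let $M$ be a model at the gauge $h/3$. Let $\Phi$ be the composition of all $\Phi_I$, where clusters with fewer points are applied first. Put $M'=\Phi(M)$ and $g=g_{M'}$.

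Each $\Phi_I$ maps $B_{b_I}(c_I)$ onto itself and is the identity outside. So $\Phi(Q_0)=Q_0$, and $M'$ lies in the stated ball. By the nesting described after Definition 4.2, on $\hat A_I$ the map $\Phi$ is $\Phi_I$ followed by a similarity. Off the cores $\{3a_I/2\le|x-c_I|\le3b_I/4\}$ it is locally a similarity.

By Lemma 4.5, on the shell $\Phi(A_I)$ the function $g$ is at least $c$ times the outer radius. Hence $\int_{\Phi(A_I)}g^{-n}\le C$.

Let $x\in\Omega$ and let $z$ lie in the core of $A_I$. Then $|x-z|\ge|z-c_I|/3\ge h(z)/6$, so $h(x)\le7|x-z|$. Thus $\Phi$ is a similarity on $B_{h(x)/7}(x)$, say of ratio $\lambda(x)$. Since $M$ is $C\varepsilon$-flat below $10^{-4}h/3$, we get $g(\Phi(x))\ge10^{-5}\lambda(x)h(x)$. A change of variables and Lemma 4.3 give $\int_{\Phi(\Omega)}g^{-n}\le C\#S$. Adding the at most $\#S$ necks finishes the proof. ∎

*Proof of the first part of Theorem 1.1.* Let $\mathcal F(X)\le E$, take $M'$ from Proposition 5.1, and normalise $Q_0=[0,1]^n$. Starting from $Q_0$, subdivide closed dyadic cubes until they satisfy
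$$\operatorname{diam}Q\le\tfrac12\varepsilon_0\min_Qg_{M'}.$$
This produces a finite tree. The parent of a leaf $Q\ne Q_0$ violates the inequality, so $g_{M'}\le C\operatorname{diam}Q$ on $Q$ and $\int_Qg_{M'}^{-n}\ge c$. Hence there are at most $k=C_{\mathcal F}(1+E)$ leaves and fewer than $2k$ nodes.

List the nodes in depth-first order. Record for each whether it is subdivided, is a leaf that meets $M'$, or is a leaf that misses $M'$. This word determines the tree and the leaves that meet $M'$, and there are at most $3^{2k+1}$ such words.

Suppose that $M_1'$ and $M_2'$ have the same word, and let $\rho=\frac12\min\{g_{M_1'},g_{M_2'}\}$. Both manifolds are $\varepsilon_0$-flat below $\rho$. They meet the same leaves, so they are $\varepsilon_0\rho$-close. By Lemma 2.5 they have the same knot type. ∎

*Proof of Proposition 1.2.* Let $g=g_{M'}$ and let $M''$ be a model of $M'$ at the gauge $g/2$. Since $g\le10d$ on $M'$, we have $M''\subset Q_0$. By Lemma 2.4, $|\mathrm{II}|\le C/g$ on $M''$, and the part of $M''$ in any leaf lies in one graph. Therefore
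$$\int_{M''}|\mathrm{II}|^m\le C\int_{M''}g^{-m}\le C\cdot\#\{\text{leaves}\}\le C_{\mathcal F}(1+\mathcal F(X)).$$
By the Chern–Lashof inequality [CL], the sum of the Betti numbers is at most the normalised total absolute curvature, and so at most $C\int|\mathrm{II}|^m$.

If $m=1$, divide $M''$ into at most $C_{\mathcal F}(1+\mathcal F(X))$ arcs, on each of which $\int g^{-1}$ is less than a small constant. The projection of the tubular neighbourhood in Lemma A.1 maps each chord homeomorphically onto its arc. So the inscribed polygon is isotopic to $M''$. ∎

## 6 Prime classes contain minimisers of $\mathcal E_L$

In this section $\mathcal F=\mathcal E_L$ and $\mathbb S^n=\mathbb R^n\cup\{\infty\}$.

**Definition 6.1 (Prime classes).** Let $M\subset\mathbb S^n$ be a closed connected smooth $m$-submanifold. Suppose that near the boundary of a Euclidean ball $B$ it coincides with an affine $m$-plane $\Pi$ through the centre. Its *summands* are then
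$$(M\setminus B)\cup(\Pi\cap B)\quad\text{and}\quad(M\cap B)\cup(\Pi\setminus B)\cup\{\infty\}.$$
An isotopy class $K$ of such manifolds is *prime* if, in every such decomposition of a member of $K$, one of the summands belongs to $K$.

If one summand is an unknotted sphere, the other is isotopic to $M$. So classes that are prime in the usual sense are prime in this sense. For a torus in $\mathbb S^3$ one summand is a $2$-sphere, which is unknotted by Alexander's theorem. Hence every class of tori in $\mathbb S^3$ is prime.

**Lemma 6.2 (Limits are admissible).** *Let $X_j$ be connected admissible sets with bounded $\mathcal E_L$ that converge in Hausdorff distance to a compact set $X$ with more than one point. Then $X$ is connected and admissible, and $\mathcal E_L(X)\le\liminf\mathcal E_L(X_j)$.*

*Proof.* **Step 1.** Connectedness passes to Hausdorff limits. We may assume that the energies converge, and we write $\mu_j=\mu_{X_j}$. Apply Proposition 3.2 with $\varepsilon_0/k$ in place of $\varepsilon$. Along a diagonal subsequence, for every $k$ the sets $\mathcal N$ eventually have constant cardinality and converge in $\mathbb R^n\times[0,\infty)$. Let $Z$ be the finite set of limit centres for $k=1$.

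For each $k$ there are only finitely many limit radii. So there is a positive function $\delta(r)$, tending to $0$ as $r\downarrow0$, with the following property. For each small dyadic $r$, all balls of radius $r$ are $\delta(r)$-good for $X_j$ once $j$ is large.

Let $x\in X$, choose $x_j\in X_j$ with $x_j\to x$, and let $P(x,r)$ be a limit point of the planes of $(x_j,r)$. Then $(x,r)$ is $\delta(r)$-flat for $X$ with this plane, so $X$ is a closed topological manifold. Moreover,
$$\liminf_{j\to\infty}\mu_j\big(B_{r/2}(x)\times\{T:\|T-P(x,r)\|>2\delta(r)\}\big)\le\delta(r)r^m. \tag{8}$$
If $r<\operatorname{dist}(x,Z)/2$ and $j$ is large, all $(x_j,s)$ with dyadic $s\le r$ are $\varepsilon_0$-flat. Lemma 3.1 then gives
$$\mathcal H^m(X_j\cap B_r(x_j))\ge(1-2\delta(r))^m\omega_mr^m. \tag{9}$$

**Step 2.** After passing to a subsequence we are in one of two cases.

**Case 1:** $\mathcal H^m(X_j)$ is bounded and $\mu_j\rightharpoonup\mu$. We take the planes $P(x,r)$ along this subsequence. Let $\bar\mu$ be the projection of $\mu$ to $\mathbb R^n$, and let $\mu^x$ be the probability measures on $G$ that disintegrate $\mu$.

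By (9), $\limsup_{r\downarrow0}\bar\mu(\overline B_r(x))/(\omega_mr^m)\ge1$ on $X\setminus Z$. This implies $\bar\mu\ge\mathcal H^m|_X$; see [AFP, Theorem 2.56].

By Besicovitch's differentiation theorem, for $\bar\mu$-a.e. $x$ the measures
$$\mu(\overline B_{r/4}(x)\times\cdot\,)\,/\,\bar\mu(\overline B_{r/4}(x))$$
converge weakly to $\mu^x$. If $x\notin Z$, then by (8) and (9) they give mass at least $1-C\delta(r)$ to the closed $2\delta(r)$-ball about $P(x,r)$. So for almost all such $x$ the planes $P(x,r)$ converge to a plane $T_x$, and $\mu^x$ is the Dirac measure at $T_x$.

Thus $T_x$ is a tangent plane of $X$, and $\mu\ge\mu_X$. As the set in (8) is open, the same bound holds for $\mu_X$, at every $x\in X$. So $X$ is admissible. The integrand of $\mathcal E_L$, set to zero for $x=y$, is non-negative and lower semicontinuous. Since $\mu_j\otimes\mu_j\rightharpoonup\mu\otimes\mu\ge\mu_X\otimes\mu_X$, the inequality for the energies follows.

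**Case 2:** $\mathcal H^m(X_j)\to\infty$. Along a subsequence the normalised measures $\mu_j$ converge weakly. Choose $(x_0,T_0)$ in the support of the limit. Then $\mu_j(U)\to\infty$ for every neighbourhood $U$ of this point. Put $H(y):=R_{x_0y}T_0$. As the energies are bounded, $\mu_j\to0$ on every compact subset of $\{(y,T):y\ne x_0,\ T\ne H(y)\}$.

Comparing this with (8) and (9), we get $P(x,r)\to H(x)$ locally uniformly on $X':=X\setminus(Z\cup\{x_0\})$. By flatness,
$$|H(x)^\perp(y-z)|=o(|y-z|)\quad\text{as }y,z\in X\text{ tend to }x\in X'.$$
So the projection to $H(x)$ is injective on $X$ near $x$, and it is open by invariance of domain. Therefore $X'$ is a $C^1$ submanifold with tangent planes $H$.

The differential of $\iota_0(y)=(y-x_0)/|y-x_0|^2$ maps $H(y)$ to $T_0$. Hence $T_0^\perp\circ\iota_0$ is locally constant on $X'$. It thus takes only countably many values on the connected set $X\setminus\{x_0\}$, and so it is constant there. Consequently the closed $m$-manifold $X$ lies in a round $m$-sphere or an $m$-plane, and it must be a round sphere. This is admissible and has energy zero. ∎

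*Proof of the second part of Theorem 1.1.* **Step 1.** Let $X_j$ be a minimising sequence, with marked points $S_j$ and gauges $h_j$ as in Section 4. Along a subsequence the $S_j$ can be labelled by one finite set $S$ so that all quotients of mutual distances converge in $[0,\infty]$. We call $I\subsetneq S$ *degenerate* if $\#I\ge2$ and $D_I/d_I\to\infty$. We then put $t_I=(d_ID_I)^{1/2}$, suppressing the index $j$.

Let $W_j$ be the complement of the shells $\{t_I/100<|x-c_I|<100t_I\}$ of the degenerate clusters. Let $M_j\in K$ be a model of $X_j$ at the gauge
$$\rho_j:=\min\{h_j/3,\ \tfrac1j\min h_j+\operatorname{dist}(\cdot,W_j)\}.$$
By (6), Lemma 4.4(b) applies at $t=t_I$ for large $j$. Cutting off the graph functions, we change $M_j$ by an isotopy in the shells $\{t_I/3<|x-c_I|<3t_I\}$ so that it coincides with $c_I+P_{t_I}$ near each sphere $\partial B_{t_I}(c_I)$. The graph estimates are preserved up to a constant factor.

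Decompose along one of these spheres and keep a summand in $K$. Repeat this with the spheres on the side that was kept. We end with a manifold $M_j^*\in K$ associated with a set $J$, which is degenerate or equal to $S$. It arises from the flattened $M_j$ by two kinds of replacement:

- for each maximal degenerate $I\subsetneq J$, the part inside $B_{t_I}(c_I)$ is replaced by a flat disc;
- if $J\ne S$, the part outside $B_{t_J}(c_J)$ is replaced by the exterior of a flat disc, together with $\infty$.

Along a subsequence $J$ is fixed. Normalise so that $J$ has diameter $1$ and $c_J=0$, where $c_S$ is any marked point. Put $Y_j:=M_j^*\setminus\{\infty\}$.

For degenerate $I\subsetneq J$ we have $t_I\to0$. If $J\ne S$, then $t_J\to\infty$ and $t_J/D_J\to0$. By the choice of $\rho_j$,
$$X_j\text{ and }Y_j\text{ are }o(1)\text{-close in every bounded set.} \tag{10}$$

**Step 2.** We claim that there is $R\ge9$ such that, for large $j$, every ball $(y,r)$ with $y\in Y_j$ is $C\varepsilon$-flat for $Y_j$ unless
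$$|y|\le R\quad\text{and}\quad1/R\le r\le R. \tag{11}$$
If $J=S$ we only consider $r\le1/4$. The number $R$ depends on the sequence, but $C$ does not. Below, $I$ runs through the maximal degenerate proper subsets of $J$.

**Case 1:** $J\ne S$ and $B_{3r}(y)$ meets $\{|x|\ge t_J/3\}$. If $r\le t_J/100$, this ball lies in $\{|x|>t_J/4\}$, where $Y_j$ is a graph of slope at most $C\varepsilon$. If $r>t_J/100$, we use that all of $Y_j$ is $C\varepsilon t_J$-close to $P_{t_J}$. Either way the ball is $C\varepsilon$-flat.

**Case 2:** $B_{3r}(y)$ meets some $B_{3t_I}(c_I)$ with $r\le t_I/100$. Then it lies in $B_{4t_I}(c_I)$, where $Y_j$ is again a graph of slope at most $C\varepsilon$.

**Case 3:** Neither of these holds. In every ball $B_{3t_I}(c_I)$ that meets $B_{3r}(y)$, both $Y_j$ and the original model $M_j$ are $C\varepsilon t_I$-close to $c_I+P_{t_I}$, and $t_I<100r$. So $Y_j$ and $M_j$ are $C\varepsilon r$-close in $B_{3r}(y)$.

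If $(y,r)$ is not $C\varepsilon$-flat, then (F3) and Lemma 4.4(a) give two marked points in $B_{15r}(y)$ whose distance lies in $[2r,8r]$. They belong to $J$, since for $J\ne S$ their norms are at most $2t_J<D_J$. Hence $r\le1/2$ and $|y|\le9$.

The two points do not belong to the same $I$, for then $r\le d_I$ and $|y-c_I|\le16d_I$, and we would be in Case 2. But the sets $I$ are exactly the groups of two or more points of $J$ that collapse to a single point as $j\to\infty$. So the distance of the two points has a positive lower bound, and (11) follows.

**Step 3.** If $J=S$ let $\psi_j$ be the identity. Otherwise $(0,4)$ is $2\varepsilon$-flat for $X_j$ by Lemma 4.1, so there is $z_j$ with $|z_j|=2$ and $\operatorname{dist}(z_j,X_j)\ge3/2$. We then put $\psi_j(x)=\iota(x-z_j)$, where $\iota$ is the inversion in the unit sphere followed by a linear reflection.

In both cases $\psi_j$ is an orientation preserving Möbius map, so $\psi_j(M_j^*)\in K$. By Step 2, and by Lemma B.1 if $J\ne S$, these manifolds are $\varepsilon_0$-flat below a constant that does not depend on $j$.

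The sets $\psi_j(X_j)$ lie in the closed unit ball and have diameters bounded away from zero. A subsequence converges to a compact set $X$. By Lemma 6.2 and Möbius invariance, $X$ is connected and admissible, and $\mathcal E_L(X)\le\lim\mathcal E_L(X_j)$.

By (10) the manifolds $\psi_j(M_j^*)$ converge to $X$ as well. Lemma 2.5, with a small constant gauge, gives $[X]=[\psi_j(M_j^*)]$ for large $j$. So $X$ has knot type in $K$ and is a minimiser. ∎

## 7 The bounds are sharp for $n=m+2$

*Proof of Proposition 1.3.* **Step 1.** By [ES] there are at least $c\,2^k$ two-bridge knots of crossing number $k\ge4$, even up to mirror images. They are prime, so their groups are pairwise non-isomorphic [GL]. Each is the plat closure of a four-strand braid with $k$ crossings. We build it from $k+2$ unit blocks in a row along the $x_1$-axis, taken from a fixed finite list of smooth blocks. For $m=1$ let $X$ be this curve.

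For $m\ge2$ place the row in $\{x_3\ge1\}$. Open the knot in an end block and lead the two ends down to $\{x_3=0\}$, which they meet in vertical segments. Spinning this arc $\gamma$ gives the smooth $m$-sphere
$$X=\{(x_1,x_2,x_3\omega):x\in\gamma,\ \omega\in\mathbb S^{m-1}\}\subset\mathbb R^{m+2}.$$
Its complement is the product of $\{x_3\ge0\}\setminus\gamma$ with $\mathbb S^{m-1}$, with the spheres over the boundary collapsed to points. So it has the group of the original knot, and we obtain $c\,2^k$ knot types.

**Step 2.** Uniformly in $k$, these manifolds have reach at least $c$ and satisfy
$$\mathcal H^m(X)\le Ck,\qquad\mathcal H^m(X\cap B_r(x))\le C\min\{r^m,r\}.$$
In particular $\operatorname{dist}(y-x,T_x)\le C|x-y|^2$ and $\|R_{xy}T_x-T_y\|\le C|x-y|$.

Let $D$ be the diameter of the set of integration variables. The integrands of $\mathcal E_L$ and $\mathcal T^q$ are at most $C_{\mathcal F}\min\{D^{q-2m},D^{-2m}\}$. Those of the other energies, including $\mathcal U_1$, $\mathcal I_2$ and $\mathcal M_3$, are at most $C\min\{1,D^{-lm}\}$. Summing over dyadic ranges of $D$ gives $\mathcal F(X)\le C_{\mathcal F}k$. This proves the first assertion.

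The same estimate applies to a row of $k$ trefoils closed by a parallel strand. By Schubert's additivity theorem this knot has bridge number $k+1$, so its stick number is at least $2k+2$. ∎

## Appendix A. Smooth models of flat sets

*Proof of Lemma 2.4.* Put $\sigma=\rho/100$. Choose a maximal family of disjoint balls $B_{\sigma_i/5}(x_i)$ with $x_i\in X$ and $\sigma_i=\sigma(x_i)$. The balls $B_{\sigma_i}(x_i)$ cover $U:=\bigcup_{x\in X}Z_x$. Their doubles have bounded overlap, and intersecting doubles have comparable radii. So there is a partition of unity $\phi_i$ on $U$, subordinate to the doubles, with $|D^k\phi_i|\le C_k\sigma_i^{-k}$. Define
$$A(y):=\sum_i\phi_i(y)P_{x_i}^\perp,\qquad v(y):=\sum_i\phi_i(y)P_{x_i}^\perp(y-x_i).$$

Fix $x\in X$ and rescale so that $s=1$. If $\phi_i$ does not vanish identically on $Z_x$, then $|x_i-x|\le3\sigma(x)$. Flatness, (F1) and (F2) give $|P_x^\perp(x_i-x)|\le C\varepsilon$ and $\|P_{x_i}-P_x\|\le C\varepsilon$. Hence $A-P_x^\perp$ and $v-P_x^\perp(\cdot-x)$ have $C^2$ norm at most $C\varepsilon$ on $Z_x$.

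Let $N(y)$ be the spectral projection of $A(y)$ for the eigenvalues above $1/2$. It is smooth and $C\varepsilon$-close to $P_x^\perp$ in $C^2(Z_x)$. Put
$$M:=\{y\in U:N(y)v(y)=0\}.$$
On $Z_x$ this equation is equivalent to $P_x^\perp Nv=0$, and the left side is $C\varepsilon$-close in $C^2$ to $P_x^\perp(\cdot-x)$. The contraction principle on each normal disc and the implicit function theorem give the asserted graph. Together with flatness, this shows that $M$ and $X$ are $C\varepsilon\rho$-close. In particular the limit points of $M$ lie in $U$, so $M$ is compact. ∎

**Lemma A.1 (Nearby manifolds are isotopic).** *There is $\eta_0=\eta_0(m,n)>0$ with the following property. Let $M$ be a model of $X$ at the gauge $\rho$, and let $M'$ be a closed $C^1$ $m$-submanifold that is $\eta_0\rho$-close to $X$. Suppose that for each $x\in X$ there is $P_x'\in G$ with*
$$|P_x'^\perp(y-z)|\le\eta_0|y-z|\quad\text{for all }y,z\in M'\cap B_{10^{-4}\rho(x)}(x).$$
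*Then $M'$ is ambient isotopic to $M$, and smoothly so if $M'$ is smooth.*

*Proof.* By the bounds of Lemma 2.4, the normal discs of radius $10^{-6}\rho(y)$ at the points $y\in M$ form a tubular neighbourhood. It contains $M'$. Let $\pi$ be its projection.

For each unit vector $e\in P_x$, the manifold $M'$ passes within $C(\varepsilon_0+\eta_0)\rho(x)$ of $x$ and of $x+10^{-5}\rho(x)e$. Hence $\|P_x'-P_x\|\le C(\varepsilon_0+\eta_0)$. So near $x$ the secants and tangents of $M'$ are almost parallel to $P_x$, while the fibres of $\pi$ are almost perpendicular to it.

Therefore $\pi|_{M'}$ is an injective local diffeomorphism. Its image is open and closed and meets every $M\cap Z_x$, so it is $M$. Sliding along the fibres and cutting off gives the isotopy. ∎

*Proof of Lemma 2.5.* We take $\varepsilon_0$ so small that $C\varepsilon_0\le\eta_0$. If $\rho/2\le\rho'\le\rho$, then Lemma A.1 shows that models at the gauges $\rho$ and $\rho'$ are isotopic. Only the values of a gauge on $X$ enter the construction. So the gauges $\min\{\rho,2^k\}$, $k\in\mathbb Z$, connect $\rho$ in finitely many such steps to every small dyadic constant. This proves the first statement.

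For the second, apply Lemma A.1 with $M'=X$ and a small constant gauge. For the third, take for $M'$ a model of $Y$ at the gauge $\rho$. ∎

## Appendix B. Flatness under inversion

**Lemma B.1 (Inverting a set that is flat near infinity).** *There is $\eta=\eta(m,n)>0$, and for each $R\ge1$ there is $r_0>0$, with the following property. Let $Y\subset\mathbb R^n\setminus B_1(0)$ be closed and meet $B_R(0)$. Suppose that each ball $(y,r)$ with $y\in Y$ is $\eta$-flat unless (11) holds. Then $\iota(Y)\cup\{0\}$ is $\varepsilon_0$-flat below $r_0$.*

*Proof.* Let $p\in\iota(Y)\cup\{0\}$ and $r\le r_0$. Let $\kappa=\kappa(m,n)$ be small, and put $\theta=\kappa\varepsilon_0/4$ and $\eta=\theta^2/8$.

**Case 1:** $r\le\kappa|p|$. Let $y=\iota^{-1}(p)$ and $s=2r|y|^2$. If $|y|\le R$, then $s<1/R$ for small $r_0$. So $(y,s)$ is $\eta$-flat in any case. The image of $B_s(y)$ contains $B_r(p)$. On $B_{2s}(y)$ the map $\iota$ differs from a similarity of ratio $|y|^{-2}$ by at most $C\kappa r$. Hence $(p,r)$ is $C(\eta+\kappa)$-flat, and we fix $\kappa$ so that $C(\eta+\kappa)\le\varepsilon_0$.

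**Case 2:** $r>\kappa|p|$. Put $t=2r/\kappa$. By (F1) it suffices to show that $(0,t)$ is $\theta$-flat. Let $s=2/(\theta t)$. For small $r_0$ we have $R\le\eta s$. Then a ball of radius $s$ centred in $Y\cap B_R(0)$ is $\eta$-flat with a plane $P$, so $Y$ and $P$ are $2\eta s$-close in $\overline B_{s/2}(0)$.

If $1/t\le|y|\le s/2$ and $|y-y'|\le2\eta s$, then $|y'|\ge1/(2t)$ and
$$|\iota(y)-\iota(y')|=\frac{|y-y'|}{|y||y'|}\le4\eta st^2=\theta t.$$
So $\iota(Y)\cup\{0\}$ and the plane $\iota(P\setminus\{0\})\cup\{0\}$ are $\theta t$-close in $\{\theta t\le|x|<t\}$. They are also $\theta t$-close in $B_{\theta t}(0)$, since both contain $0$. ∎
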